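\documentclass[leqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Fact}[Th]{Fact}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mix}{Mix}

\begin{document}
\title[Sparse orbits in topological models]{Polynomial and prime orbits in topological models of ergodic systems}
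\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Jewett--Krieger theorem has no analogue for averages along nonlinear polynomials or primes: for a generic transformation, and also for a generic mixing one, these averages diverge somewhere in every minimal or uniquely ergodic model. We then characterize the ergodic systems that have a strictly ergodic model with uniformly equidistributed polynomial and prime orbits. This property depends only on the Pinsker factor, so every K-system has it. We also prove the conjecture of Fr\k{a}czek, Kanigowski and Lema\'nczyk that every aperiodic ergodic system has a strictly ergodic model in which the prime number theorem fails.
\end{abstract}
\maketitle

\section{Introduction}

Let $S$ be a homeomorphism of a compact metric space $Y$, and let $a=(a_n)$ be a sequence of integers. We are interested in the averages
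\begin{equation}\label{avg}
A_N^af(y)=\frac1N\sum_{n=1}^Nf(S^{a_n}y),
\end{equation}
above all when $a_n=P(n)$ for some $P\in\Z[X]$, or when $a_n=p_n$ is the $n$-th prime. In these cases they converge almost everywhere with respect to any invariant measure \cite{Bo,Wi}. Convergence for every $y\in Y$ and $f\in C(Y)$ is much more delicate. In the case of primes it is called a prime number theorem for $(Y,S)$.

A \emph{model} of a measure-preserving system $(X,\mu,T)$ is a topological system $(Y,S)$ together with an invariant measure $\nu$ that makes it isomorphic to $(X,\mu,T)$. By the theorem of Jewett and Krieger \cite{Je,Kr}, every ergodic system has a strictly ergodic model. Thus for $a_n=n$, convergence at every point puts no restriction on the isomorphism type of an ergodic system. Our aim is to find out what happens for sparse sequences.

Convergence at every point is known for nilsystems \cite{Le,GT}, and, along primes or along squares, for certain skew products and weakly mixing systems \cite{KLR,Kan,rigid}. Strictly ergodic counterexamples were built by Pavlov \cite{Pa}, and then in \cite{KLR,FKL}. Kasprzak \cite{Kas} constructed, for any distinct $k,l>1$, a regular Toeplitz system in which the averages converge along $n^l$ but not along $n^k$. These counterexamples leave open whether the divergence can be removed by a change of model. For regular Toeplitz systems it always can, since they are measurably isomorphic to odometers. We show that for most systems it cannot.

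We work with \emph{sparse} and with \emph{well spread} sequences, which are defined in Section \ref{prelim}. For nonconstant $P\in\Z[X]$ the sequences $P(n)$ and $P(p_n)$ are well spread. They are also sparse, with the exception of $P(n)$ for linear $P$.

\begin{Th}\label{generic}
Let $\cS$ be a countable family of sparse sequences. For a generic measure-preserving transformation $T$, and also for a generic mixing transformation $T$, the following holds.

Let $(Y,S,\nu)$ be any minimal or uniquely ergodic model of $T$, or of a nontrivial factor of $T$. Then for a residual set of $y\in\supp\nu$ and every $a\in\cS$, the measures
\[
\frac1N\sum_{n=1}^N\delta_{S^{a_n}y}
\]
converge to $\nu$ along one subsequence, and to a point mass along another.
\end{Th}

In particular, there is a mixing transformation none of whose minimal or uniquely ergodic models satisfies a prime number theorem, or has everywhere convergent averages along even one nonlinear polynomial. To our knowledge this is the first obstruction to these properties that is invariant under measure-theoretic isomorphism. M\"obius disjointness behaves in the opposite way: it holds in all uniquely ergodic models of a generic transformation \cite{AKLR}.

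It is then natural to ask which systems do have good models. Call $(Y,S)$ \emph{$\cS$-uniform} if it has an invariant measure $\nu$ such that $A_N^af\to\int f\,d\nu$ uniformly for all $f\in C(Y)$ and $a\in\cS$. We use the notation (\ref{avg}) for measure-preserving systems as well.

\begin{Th}\label{criterion}
Let $\cS$ be a nonempty countable family of well spread sequences, and let $(X,\mu,T)$ be ergodic. The following are equivalent.
\begin{enumerate}
\item $X$ has a strictly ergodic, zero-dimensional, $\cS$-uniform model.
\item $X$ is a measure-theoretic factor of some $\cS$-uniform system.
\item For every measurable partition $(B_1,\dots,B_d)$ of $X$, every finite $\cS_0\subset\cS$ and every $\eps>0$ there are measurable $g_1,\dots,g_d\geqslant0$ with $\sum g_i=1$ such that, for all $i$ and all $a\in\cS_0$,
\[
\|g_i-\one_{B_i}\|_1<\eps\quad\text{and}\quad\limsup_{N\to\infty}\Big\|A^a_Ng_i-\int g_i\,d\mu\Big\|_\infty<\eps.
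\]
\item The Pinsker factor of $X$ satisfies \textup{(1)}.
\end{enumerate}
\end{Th}

\begin{Cor}\label{Kcor}
Every K-system has a strictly ergodic model in which the orbits along $P(n)$ and along $P(p_n)$, for all nonconstant $P\in\Z[X]$, are equidistributed uniformly in the starting point.
\end{Cor}

Thus the K-property guarantees a good model, while mixing does not. The models in Corollary \ref{Kcor} are in particular mixing systems with a prime number theorem, as asked for in \cite[Problem 1.4]{Kan}. Theorem \ref{criterion} concerns uniform equidistribution only. We do not characterize the systems with a model in which the averages merely converge at every point, and we do not decide whether (3) holds for, say, horocycle flows.

Finally, bad models always exist. For the primes this is the Working Conjecture of \cite{FKL}, which was left open there even for general odometers.

\begin{Th}\label{bad}
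Let $\cS$ be a countable family of sparse sequences. Every aperiodic ergodic system has a strictly ergodic model $(Y,S)$ with a clopen set $E$ such that, for a residual set of $y\in Y$ and every $a\in\cS$,
\[
\liminf_{N\to\infty}A^a_N\one_E(y)=0\quad\text{and}\quad\limsup_{N\to\infty}A^a_N\one_E(y)=1.
\]
\end{Th}

In Section \ref{secgen} we prove Theorem \ref{generic}, by showing that for a generic transformation \emph{every} set $E$ of positive measure satisfies $\limsup\|A_N^a\one_E\|_\infty=1$. The classical Baire category arguments, as in \cite{JR}, fix the transformation and produce a generic bad set. This is not enough here, since a model may avoid all such sets. We plant copies of an orbit segment along random translates of the sequence, in such a way that the effect survives any small change of $E$.

In Section \ref{secmodel} we prove that (1), (2) and (3) in Theorem \ref{criterion} are equivalent. As in \cite{HR} we look for a generating algebra of sets with uniformly convergent averages, and in the spirit of \cite{BR} we approximate the isomorphism by joinings. The idea of obtaining uniform bounds on ergodic averages from the Lov\'asz Local Lemma is due to Bernshteyn \cite{Be}, who applied it to the shift on $[0,1]^\Gamma$. Condition (4) is treated in Section \ref{secpinsker}.

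In Section \ref{secbad} we prove Theorem \ref{bad}. As in \cite{Pa}, we prescribe symbols along the sequence, but now without changing a given isomorphism type.

\section{Preliminaries and facts}\label{prelim}

All measure-preserving systems are invertible and act on standard probability spaces. We omit the superscript in $A_N^a$ when $a$ is fixed. The adjoint of $A_N$ is $A_N^*h=\frac1N\sum_{n\leqslant N}h\circ T^{-a_n}$.

\subsection{Sequences}
Throughout, the terms $a_n$ are nonzero integers of the same sign, and $|a_n|$ is strictly increasing. The sequences $P(n)$ and $P(p_n)$ have this form after we delete finitely many terms, which affects none of our conclusions.

\begin{Def}
Let
\[
\rho(N)=\max_{u\neq0}\#\{(n,n')\in[1,N]^2:a_n-a_{n'}=u\}.
\]
The sequence is \emph{sparse} if $\rho(N)=o(N)$. An index $n\leqslant N$ is \emph{$L$-isolated} if $|a_n-a_{n'}|>L$ for all other $n'\leqslant N$.
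\end{Def}
All but at most $2L\rho(N)$ indices $n\leqslant N$ are $L$-isolated.

\begin{Def}
The sequence is \emph{well spread} if there are $C\geqslant1$ and $c\in(0,1)$ such that for every $N$ we have $|a_N|\leqslant CN^C$ and
\begin{equation}\label{spread}
\#\{n\leqslant N:a_n\in F\}\leqslant CN\left(|F|/|a_N|\right)^c
\end{equation}
whenever $F\subset\R$ is a finite union of intervals of length at least $|a_N|N^{-c}$. Here $|F|$ is the Lebesgue measure of $F$.
\end{Def}

\begin{Lemma}
Let $P\in\Z[X]$ have degree $d\geqslant1$, and let $b_n=n$ or $b_n=p_n$. Then $a_n=P(b_n)$ is well spread. It is sparse unless $d=1$ and $b_n=n$.
\end{Lemma}
\begin{proof}
After deleting initial terms and changing the sign, we can assume that $P$ and its first $d$ derivatives are positive at $b_1$. Put $c=1/(4d)$. In (\ref{spread}) we can assume that $N^{-c}\leqslant|F|/a_N\leqslant1$, so that $F$ has at most $N^c$ components. Since $P$ is convex on $[b_1,\infty)$ and $P(b_1+s)-P(b_1)\geqslant s^d$, the preimage of $F$ in $[b_1,\infty)$ consists of at most $N^c$ intervals, of total length at most $|F|^{1/d}\ll b_N(|F|/a_N)^{1/d}$. An interval of length $\Lambda$ contains $O(\Lambda N/b_N+\sqrt N)$ terms $b_n$; for primes this is the Brun--Titchmarsh inequality. So the left side of (\ref{spread}) is
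\[
\ll N(|F|/a_N)^{1/d}+N^{c+1/2}\ll N(|F|/a_N)^c.
\]

Let $d\geqslant2$ and $P(b)-P(b')=u\ne0$. Then $b-b'$ divides $u$, and each value of $b-b'$ gives at most $d-1$ solutions. The divisor bound yields $\rho(N)=N^{o(1)}$. For $d=1$ and $b_n=p_n$, the sieve bound for pairs of primes with a given difference \cite[Chapter 3]{MV} yields $\rho(N)\ll p_N\log\log p_N/\log^2p_N=o(N)$.
\end{proof}

\subsection{Generic transformations}
Fix a nonatomic space $(X,\mu)$. Let $\Aut$ be the Polish group of its automorphisms, with the weak topology. A base of neighbourhoods of $T_0$ is given by the conditions
\begin{equation}\label{nbhd}
\abs{\mu(E\cap T^{-t}E')-\mu(E\cap T_0^{-t}E')}<\delta\quad\text{for all }E,E'\in\cP,
\end{equation}
where $t=1$, $\delta>0$, and $\cP$ is a finite partition. The set $\Mix$ of mixing transformations is dense in $\Aut$ by the conjugacy lemma \cite{Ha}. We give $\Mix$ the finer \emph{leash topology}, in which (\ref{nbhd}) is required for all $t\in\Z$ at once, with the same $\delta$. Tikhonov \cite{Ti} proved that this topology is Polish. A property is \emph{generic} if it holds on a residual subset of $\Aut$ or of $\Mix$, respectively.

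\begin{Fact}[\cite{BH}]\label{BH}
If $T$ is mixing, then $A^a_Nf\to\int f\,d\mu$ in $L^2$ for all $f\in L^2$ and all sequences $a$.
\end{Fact}

\subsection{Probabilistic tools}
Let $(\omega_q)$ be independent random variables.

\begin{Fact}[\cite{Mc}]\label{McD}
Suppose that $Z$ is a function of finitely many $\omega_q$, and that changing $\omega_q$ changes $Z$ by at most $w_q$. Then $\Pr(|Z-\E Z|>s)\leqslant2\exp(-2s^2/\sum w_q^2)$.
\end{Fact}

\begin{Fact}[Local Lemma, {\cite[Chapter 5]{AS}}]\label{LLL}
Consider finitely many events, each determined by a set of the variables $\omega_q$. Write $E'\sim E$ if $E'\neq E$ and the two sets intersect. If there are numbers $x_E\in[0,1)$ with $\Pr(E)\leqslant x_E\prod_{E'\sim E}(1-x_{E'})$ for all $E$, then with positive probability none of the events occurs.
\end{Fact}

\section{Main result for generic systems}\label{secgen}

Fix a sparse sequence $a$.

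\begin{Th}\label{focus}
For a generic $T\in\Aut$, and for a generic $T\in\Mix$, every set $E$ with $\mu(E)>0$ satisfies
\[
\limsup_{N\to\infty}\|A_N\one_E\|_\infty=1.
\]
\end{Th}

For an integer $m\geqslant5$ and a set $B$ with $\mu(B)\geqslant1/m$, let $O(B,m)$ be the set of $T\in\Aut$ for which there are $N\geqslant m$ and $h\geqslant0$ with $\int h\,d\mu=1$ such that
\begin{equation}\label{robust}
\int_B\min(A_N^*h,m^2)\,d\mu>1-\frac3m.
\end{equation}
This set is open, because $A_N^*h\in L^1$ depends continuously on $T$.

\begin{Lemma}\label{plant}
The set $O(B,m)$ is dense in $\Aut$, and $O(B,m)\cap\Mix$ is dense in $\Mix$.
\end{Lemma}
\begin{proof}
Fix $T_0$ and a finite partition $\cP$. We can assume that $B$ is a union of atoms of $\cP$. We will choose $L$ large and then $N$ large. Put $\alpha=\mu(B)$ and $\beta=1/(mLN)$.

Consider independent random points $x$ and $x_b$, $b\in\Z$, all with law $\mu$. Independently of them, \emph{mark} each $b\in\Z$ with probability $\beta$. Let $\Omega$ be the resulting probability space. Let $\widetilde T$ act on it by applying $T_0$ to $x$ and shifting the points $x_b$ and the marks to the left. This is the product of $T_0$ and a Bernoulli shift, so it is mixing if $T_0$ is.

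For each marked $b$ and each $n\leqslant N$ let $I(b,n)=b+a_n+[0,L)$. We \emph{keep} this interval if it is disjoint from all the other ones. For $t\in\Z$ put
\[
z_t=\begin{cases}T_0^jx_b&\text{if $t=b+a_n+j$ lies in a kept interval $I(b,n)$,}\\ T_0^tx&\text{otherwise.}\end{cases}
\]
Then $z_t=z_0\circ\widetilde T^t$. Conditionally on the marks, $z_0$ has law $\mu$. Hence we can identify the measure spaces $\Omega$ and $X$ in such a way that $\{z_0\in E\}$ corresponds to $E$ for each $E\in\cP$. Let $T\in\Aut$ correspond to $\widetilde T$. For $E,E'\in\cP$ we have $\mu(E\cap T^{-t}E')=\Pr(z_0\in E,\ z_t\in E')$.

We first check that $T\in O(B,m)$. Let
\[
h=\frac1{\alpha\beta L}\#\{0\leqslant j<L:\ -j\text{ is marked and }T_0^jx_{-j}\in B\}.
\]
Then $\int h=1$, and $A_N^*h$ is $m/\alpha$ times the number of pairs $(n,j)$ for which $b=-a_n-j$ is marked and $T_0^jx_b\in B$. So $A_N^*h\geqslant m/\alpha$ on the event $W$ that $0$ lies in a kept interval and $z_0\in B$. Note that $m/\alpha\leqslant m^2$.

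If $n$ is $L$-isolated and $b$ is marked, then $I(b,n)$ can only meet intervals coming from other marks. It is therefore kept with conditional probability at least $1-2LN\beta=1-2/m$. For each $n$ there are $L$ values of $b$ with $0\in b+a_n+[0,L)$, and kept intervals are disjoint. Thus
\[
\Pr(W)\geqslant\alpha\,(N-2L\rho(N))\,L\beta\left(1-\frac2m\right)>\frac\alpha m\left(1-\frac3m\right)
\]
for large $N$. This gives (\ref{robust}).

We now check that $T$ is close to $T_0$. The probability that an endpoint of some $I(b,n)$ lies between $0$ and $t$ is at most $2(|t|+1)N\beta\leqslant2(|t|+1)/L$. For all other configurations of marks, $(z_0,z_t)$ has the same conditional law as $(x,T_0^tx)$. So for large $L$ we get (\ref{nbhd}) for any given finite set of $t$. This proves density in $\Aut$.

Suppose that $T_0$ is mixing. Before choosing $L$, fix $t_0$ such that
\[
\abs{\mu(E\cap T_0^{-s}E')-\mu(E)\mu(E')}<\delta/3\quad\text{for }|s|\geqslant t_0\text{ and }E,E'\in\cP.
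\]
It remains to consider $|t|\geqslant t_0$. Conditionally on the marks, either $z_0$ and $z_t$ are independent, or $(z_0,z_t)$ has the law of $(x,T_0^sx)$ for some $s$. In the second case $s=t$, unless $0\in I(b,n)$ and $t\in I(b,n')$ for a marked $b$ and some $n\neq n'$, and then $s=t-(a_{n'}-a_n)$. At most $2t_0\rho(N)$ pairs $(n,n')$ give $|s|<t_0$. So the probability that $|s|<t_0$ is at most $2t_0\rho(N)L\beta\leqslant2t_0\rho(N)/N$. For large $N$ this is less than $\delta/3$, uniformly in $t$, and (\ref{nbhd}) follows for all $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{focus}]
Let $\mathcal B$ be a countable dense subset of the measure algebra. By Lemma \ref{plant}, a generic $T$ belongs to $O(B,m)$ for all $m\geqslant5$ and all $B\in\mathcal B$ with $\mu(B)\geqslant1/m$. Given $E$ and $m>\max(4,2/\mu(E))$, choose $B\in\mathcal B$ with $\mu(E\triangle B)<m^{-3}$, and take $N\geqslant m$ and $h$ as in (\ref{robust}). Then
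\[
\|A_N\one_E\|_\infty\geqslant\int h\,A_N\one_E\,d\mu\geqslant\int_E\min(A_N^*h,m^2)\,d\mu>1-\frac4m.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
Since $\cS$ is countable, it is enough to treat one sequence. Let $(f_i)$ be dense in $L^2(\mu)$. For each $m$, the set of $T$ such that some $N\geqslant m$ satisfies $\|A_Nf_i-\int f_i\|_2<1/m$ for all $i\leqslant m$ is open, and it contains $\Mix$ by Fact \ref{BH}. So for a generic $T$ in either space there are $N_j\to\infty$ with $A_{N_j}f\to\int f$ in $L^2$ for all $f\in L^2$. This property passes to factors, and so does the conclusion of Theorem \ref{focus}.

Let $(Y,S,\nu)$ be as in the statement. In both cases $\supp\nu$ is minimal, and we can assume that it equals $Y$. Along a subsequence of $(N_j)$, the empirical measures of $\nu$-almost every point converge to $\nu$. Hence the points whose empirical measures have $\nu$ as a limit point form a dense $G_\delta$ set.

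Let $G_m$ be the set of $y$ for which there are $N\geqslant m$ and an open set of diameter less than $1/m$ that contains $S^{a_n}y$ for more than $(1-1/m)N$ indices $n\leqslant N$. This set is open. To see that it is dense, let $U\subset Y$ be open and nonempty. By minimality $Y=\bigcup_{j=0}^{L}S^{-j}U$ for some $L$. Choose a nonempty open set $V$ such that $S^jV$ has diameter less than $1/m$ for $0\leqslant j\leqslant L$. As $\nu(V)>0$, Theorem \ref{focus} gives $N\geqslant m$ and $y\in Y$ with $A_N\one_V(y)>1-1/m$. Then $S^jy\in G_m$ for $0\leqslant j\leqslant L$, and one of these points lies in $U$.

By compactness, for each $y\in\bigcap_mG_m$ some subsequence of the empirical measures converges to a point mass.
\end{proof}

\section{Construction of good models}\label{secmodel}

In Theorem \ref{criterion} the implication (1)$\Rightarrow$(2) is trivial. Assume (2), and lift a partition of $X$ to the $\cS$-uniform system. By regularity of the measure and Urysohn's lemma, it can be approximated in $L^1$ by a continuous partition of unity $(f_i)$. Conditional expectation onto $X$ commutes with $A_N^a$ and contracts $L^1$ and $L^\infty$. So the functions $g_i=\E[f_i\,|\,X]$ give (3).

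In the rest of this section we assume (3) and prove (1). If $X$ is finite, the $L^1$ and $L^\infty$ norms are equivalent, and $X$ itself is the required model. So we assume that $X$ is aperiodic.

We will construct a sequence of subshifts, each joined with $X$. At every step we overwrite a small proportion $\eta$ of each point by words that are almost determined by $X$ and have almost constant averages. This multiplies the oscillation of the long averages by $1-\eta$, and the conditional variance of a symbol given $X$ by $1-\eta^2$, up to small errors. We then let $\eta\to0$ slowly.

\subsection{Oscillation}
Let $\Sigma$ be a finite alphabet and $\sigma$ the left shift on $\Sigma^\Z$. A \emph{function of radius $r$} is a function $f:\Sigma^\Z\to[0,1]$ that depends only on the coordinates in $[-r,r]$. For a subshift $Y\subset\Sigma^\Z$ put
\begin{align*}
e^a(Y,f)&=\limsup_{N\to\infty}\sup_{y,z\in Y}\abs{A_N^af(y)-A_N^af(z)},\\
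D^a_N(Y,f)&=\sup_{y,z\in Y}\max_I\frac1N\Big|\sum_{n\in I}\big(f(\sigma^{a_n}y)-f(\sigma^{a_n}z)\big)\Big|,
\end{align*}
where $I$ runs over the subintervals of $[1,N]$. A sum over $I$ is a difference of two initial sums, so
\begin{equation}\label{De}
\limsup_{N\to\infty}D_N^a(Y,f)\leqslant2e^a(Y,f).
\end{equation}

\begin{Lemma}\label{cuts}
Let $f$ have radius $r$. If every word of length $|a_N|+2r$ of a subshift $Y'$ is a concatenation of at most $s+1$ words of $Y$, then
\[
D_N^a(Y',f)\leqslant(2s+1)D_N^a(Y,f)+4rs/N.
\]
\end{Lemma}
\begin{proof}
For two points of $Y'$, the relevant coordinates contain at most $2s$ places where one of the points passes from one word of $Y$ to the next. Each such place splits the window $[a_n-r,a_n+r]$ for at most $2r$ values of $n$. As $a$ is monotone, the remaining $n$ form at most $2s+1$ intervals, on each of which both points can be replaced by points of $Y$.
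\end{proof}

\subsection{Patching}\label{patching}
Fix a subshift $Y$, integers $m\geqslant2$ and $R,H\geqslant1$, and put $\eta=1/m$. Suppose that for every $y\in Y$ some positions $t\in\Z$ are declared \emph{clean}, according to the word $y[t-R,t+R]$. Suppose also that for any $y,z\in Y$, among any $H$ consecutive positions there is one that is clean for both.

\begin{Def}
Let $\ell>8(R+H)$ be even. An \emph{$\ell$-patching} of $y\in Y$ is a point $y'\in\Sigma^\Z$ obtained as follows. Pick integers $b_i\in[i\ell,i\ell+\ell/2)$ for $i\in\Z$, and call the intervals $J_i=[b_i,b_{i+1})$ \emph{blocks}. For each $q\in\Z$ \emph{choose} one block $J_i$ with $qm\leqslant i<(q+1)m$, and a point $z_q\in Y$. Let $u_q$ and $v_q$ be the first and the last position in $[b_i+R,b_{i+1}-R)$ that are clean for both $y$ and $z_q$. Put $y'=z_q$ on each $[u_q,v_q)$, and $y'=y$ elsewhere. The positions $u_q,v_q$ are called \emph{cuts}.
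\end{Def}

Distinct cuts are more than $R$ apart. If $f$ has radius $r\leqslant R$, then $f(\sigma^sy')=f(\sigma^sy)$ for $s$ outside the chosen blocks. If $s$ lies in the block chosen for $q$, at distance more than $2R+H$ from its ends, then $f(\sigma^sy')=f(\sigma^sz_q)$.

For a well spread sequence with constants $C,c$, we call $N$ \emph{long} if $|a_N|N^{-c}>\ell$. Since $|a_N|\geqslant N$, all large $N$ are long. The norm of a signed measure below is its total variation.

\begin{Lemma}\label{patch}
Fix a finite family $\cS_0$ of well spread sequences, an integer $K$, and $\delta>0$. The following holds for all sufficiently large even $\ell$.

Let $y\in Y$. Let $\kappa_s$, $s\in\Z$, be finitely supported probability measures on $Y$ with $\|\kappa_{s+1}-\sigma_*\kappa_s\|\leqslant\ell^{-2}$. Let $K$ families $(f_s)_{s\in\Z}$ of functions of radius $R$ be given. Then there is an $\ell$-patching $y'$ of $y$, with $\sigma^{qm\ell}z_q\in\supp\kappa_{qm\ell}$ for all $q$, such that for every $a\in\cS_0$, every long $N$ and every $t\in\Z$, writing $s_n=t+a_n$,
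\begin{enumerate}[\upshape(i)]
\item at most $(\eta+\delta)N$ of the positions $s_1,\dots,s_N$ lie in chosen blocks;
\item for each of the $K$ families,
\[
\Big|\frac1N\sum_{n=1}^N\Big(f_{s_n}(\sigma^{s_n}y')-(1-\eta)f_{s_n}(\sigma^{s_n}y)-\eta\int f_{s_n}\,d\kappa_{s_n}\Big)\Big|\leqslant\delta.
\]
\end{enumerate}
\end{Lemma}
\begin{proof}
We make all choices independently at random. The points $b_i$ and the indices of the chosen blocks are uniformly distributed, and $\sigma^{qm\ell}z_q$ has law $\kappa_{qm\ell}$. Let $\omega_q$ consist of $z_q$, the index chosen for $q$, and the $b_i$ with $qm\leqslant i<(q+1)m$. Both $f_s(\sigma^sy')$ and the event that $s$ lies in a chosen block depend only on those $\omega_q$ for which
\[
s\in W_q=[(qm-1)\ell,(qm+m+1)\ell).
\]
Each $W_q$ has length at most $2m\ell$, and each $s$ lies in at most two of them.

Conditionally on all the $b_i$, a position $s$ lies in a chosen block with probability exactly $\eta$. It is within $2R+H$ of some $b_i$ with probability $O((R+H)/\ell)$. For $s\in W_q$ the law of $\sigma^sz_q$ is within $2m/\ell$ of $\kappa_s$. Therefore
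\[
\E f_s(\sigma^sy')=(1-\eta)f_s(\sigma^sy)+\eta\int f_s\,d\kappa_s+O\left(\frac{R+H+m}\ell\right),
\]
and we take $\ell$ so large that the error is at most $\delta/2$.

Fix $a$, $t$ and a long $N$, and let $w_q=\frac1N\#\{n\leqslant N:s_n\in W_q\}$. Then $\sum w_q\leqslant2$ and $w_q\leqslant2m\ell/N$. Also $W_q$ is contained in an interval of length $2m|a_N|N^{-c}$, so (\ref{spread}) gives $w_q\leqslant2mCN^{-c^2}$. Let $E$ be the event that (i) fails, or the event that (ii) fails for one given family. By Fact \ref{McD},
\[
\Pr(E)\leqslant2\exp\left(-\frac{\delta^2}{4\max_qw_q}\right)\leqslant2\exp\left(-\gamma N^\gamma-\frac{\gamma N}\ell\right),
\]
where $\gamma\in(0,1)$ depends only on $\cS_0$, $m$ and $\delta$. Put $x_E=2\exp(-\gamma N^\gamma)$.

A given $\omega_q$ is involved in at most $2(K+1)|\cS_0|m\ell N$ events with a given $N$, and every long $N$ exceeds $(\ell/C)^{1/C}$. So for large $\ell$, the sum of $x_E$ over all events involving $\omega_q$ is at most $\gamma/(4\ell)$. An event with parameter $N$ involves at most $2N$ variables. Using $1-x\geqslant e^{-2x}$ for $0\leqslant x\leqslant1/2$, we get
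\[
\prod_{E'\sim E}(1-x_{E'})\geqslant\exp(-\gamma N/\ell).
\]
By Fact \ref{LLL}, any finite number of the events can be avoided. Each $\omega_q$ takes finitely many values, so by compactness all of them can be avoided.
\end{proof}

The next estimate holds for all $N$, long or not.

\begin{Lemma}\label{transient}
Let $\delta\leqslant\eta$, and let $Y'$ be the orbit closure of a set of $\ell$-patchings of points of $Y$, each satisfying \textup{(i)}. If $a\in\cS_0$ has constants $C,c$, and $f$ has radius $r\leqslant R$, then for all $N$
\[
D_N^a(Y',f)\leqslant13D_N^a(Y,f)+24r/N+16C\eta^c.
\]
\end{Lemma}
\begin{proof}
The block chosen for $q$ lies in $[qm\ell,(q+1)m\ell+\ell/2)$. So an interval of length $\Lambda$ meets at most $\Lambda/(m\ell)+9/4$ chosen blocks.

If $|a_N|\leqslant m\ell$, an interval of length $|a_N|+2r\leqslant(m+1)\ell$ meets at most three chosen blocks. It contains at most six cuts, and Lemma \ref{cuts} applies.

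Let $|a_N|>m\ell$. It suffices to show that for each of our patchings and each $t$, at most $8C\eta^cN$ of the positions $t+a_n$, $n\leqslant N$, lie in chosen blocks. For long $N$ this follows from (i). Otherwise $\ell\geqslant|a_N|N^{-c}$. At most $4|a_N|/(m\ell)$ chosen blocks meet the interval between $t$ and $t+a_N$, and each is contained in an interval of length $2\ell$. So we can apply (\ref{spread}) with $|F|\leqslant8\eta|a_N|$.
\end{proof}

\subsection{The inserted words}
A \emph{joining} of $X$ with a subshift $Y$ is a $T\times\sigma$-invariant probability measure on $X\times Y$ with first marginal $\mu$. The next lemma is the only place where (3) is used.

\begin{Lemma}\label{kernel}
Let $\lambda$ be a joining of $X$ with $Y\subset\Sigma^\Z$. Let $\Phi$ be a finite set of measurable functions $X\to[0,1]$, let $\cS_0\subset\cS$ be finite, and let $L\in\N$, $\delta>0$. Then there are a measurable $\psi:X\to\Sigma$, a finite set $Z\subset Y$, and probability measures $\kappa_x$ on $Z$ depending measurably on $x\in X$, such that
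\begin{enumerate}[\upshape(a)]
\item $\|\kappa_{Tx}-\sigma_*\kappa_x\|\leqslant2/L$ for all $x$;
\item $\abs{\int\varphi(x)F(\psi(x))\,d\mu-\int\varphi(x)F(y(0))\,d\lambda}\leqslant\delta$ for all $\varphi\in\Phi$ and $F:\Sigma\to[0,1]$;
\item $\int\kappa_x\{z:z(0)\neq\psi(x)\}\,d\mu\leqslant\delta$;
\item for all $f:Y\to[0,1]$ and $a\in\cS_0$, the function $f^\sharp(x)=\int f\,d\kappa_x$ satisfies $\limsup_N\|A_N^af^\sharp-\int f^\sharp\,d\mu\|_\infty\leqslant\delta$.
\end{enumerate}
\end{Lemma}
\begin{proof}
By uniform approximation we can assume that each $\varphi\in\Phi$ takes finitely many values. Take a Rokhlin tower with base $V$ and height $M>4L/\delta$ that covers all but $\delta/4$ of $X$. Split $V$ into finitely many cells $V'$ on which $\varphi\circ T^j$ is constant for all $\varphi\in\Phi$ and $0\leqslant j<M$. As $\mu$ is nonatomic, we can assign to each $x\in V$ a word $w_x$ of $Y$ of length $M$ so that, for every cell $V'$ and every word $w$,
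\[
\mu\{x\in V':w_x=w\}=\lambda\{(x,y):x\in V',\ y[0,M)=w\}.
\]
Put $\psi(T^jx)=w_x(j)$ for $x\in V$ and $0\leqslant j<M$, and let $\psi$ be constant outside the tower. By invariance of $\lambda$, the two integrals in (b) agree when $x$ is restricted to the tower. This proves (b).

For $x$ outside a set of measure $\delta/2$, the word $(\psi(T^jx))_{0\leqslant j<L}$ is a word of $Y$. So there is a measurable $Q:X\to Y$ with finite range $Z_0$ such that, outside this set, $Q(x)(j)=\psi(T^jx)$ for $0\leqslant j<L$. Apply (3) to the partition into the level sets of $Q$, with $\eps=\delta/(2|Z_0|)$. We obtain functions $(g_z)_{z\in Z_0}$. Let $Z=\bigcup_{j=0}^{L-1}\sigma^jZ_0$, and
\[
\kappa_x=\frac1L\sum_{j=0}^{L-1}\sum_{z\in Z_0}g_z(T^{-j}x)\,\delta_{\sigma^jz}.
\]
In $\kappa_{Tx}-\sigma_*\kappa_x$ all but two values of $j$ cancel, which gives (a). The integral in (c) equals
\[
\frac1L\sum_{j=0}^{L-1}\int\sum_{z\in Z_0}g_z(x)\one_{z(j)\neq\psi(T^jx)}\,d\mu\leqslant\frac\delta2+\sum_{z\in Z_0}\|g_z-\one_{Q=z}\|_1\leqslant\delta.
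\]
Finally $f^\sharp=\frac1L\sum_{j,z}f(\sigma^jz)\,g_z\circ T^{-j}$, which gives (d).
\end{proof}

\subsection{The inductive construction}
Let $(B_i)$ be dense in the measure algebra of $X$, and let $\cS_1\subset\cS_2\subset\dots$ be finite sets with union $\cS$. We view a point $y\in(\{0,1\}^k)^\Z$ as an array with rows $y_1,\dots,y_k$. Let $\cF_k$ be the finite set of indicator functions that depend only on the first $k$ rows and on the coordinates in $[-k,k]$. Put
\[
m_k=\lceil\sqrt k\rceil+1,\qquad\eta_k=1/m_k,\qquad\delta_k=4^{-k},\qquad\theta_k=\tfrac14-2^{-k-1}.
\]

We construct subshifts $Y_k\subset(\{0,1\}^k)^\Z$, joinings $\lambda_k$ of $X$ with $Y_k$, and integers $R_1<R_2<\dots$. A position $t$ is \emph{clean} for $y\in Y_k$ if, for every $j<k$, the first $j$ rows of $y[t-R_j,t+R_j]$ form a word of $Y_j$. We will maintain the following properties.
\begin{enumerate}[(I)]
\item For $j<k$, the first $j$ rows of any word of $Y_k$ of length $R_j$ form a concatenation of at most two words of $Y_j$.
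\item There is an integer $H_k\geqslant0$ such that, for every $y\in Y_k$, every interval $I$ contains at most $\theta_k|I|+H_k$ positions that are not clean.
\end{enumerate}
For $i\leqslant k$ let $g_k^i(x)=\E_{\lambda_k}[y_i(0)\,|\,x]$. We start with $Y_1=\{0,1\}^\Z$ and with the joining given by $y_1(t)=\one_{B_1}(T^tx)$.

Suppose that $Y_k$ and $\lambda_k$ are defined. By (\ref{De}) we can choose $R_k\geqslant4k$, larger than the previous $R_j$, so that for all $a\in\cS_k$ and $f\in\cF_k$
\begin{equation}\label{Rk}
|a_N|>R_k/2\quad\Longrightarrow\quad N\geqslant k^2\ \text{ and }\ D_N^a(Y_k,f)\leqslant2e^a(Y_k,f)+1/k.
\end{equation}
By (II), the assumptions of Section \ref{patching} hold for $Y_k$ with $R=R_k$, $H=4H_k+1$ and $m=m_k$. Let
\[
\Phi=\{1\}\cup\{g_j^i:i\leqslant j\leqslant k\},\qquad K=|\cF_k|+k(|\Phi|+k).
\]
Take $\ell$ so large that Lemma \ref{patch} holds for this $K$, for $\delta_k$, and for the family consisting of $\cS_k$ and the sequence $a_n=n$. We will impose one more lower bound on $\ell$ below. Apply Lemma \ref{kernel} to $\lambda_k,\Phi,\cS_k,\delta_k$ and $L=2\ell^2$. Write $\psi=(\psi^1,\dots,\psi^k)$ and put
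\[
h^i=(1-\eta_k)g_k^i+\eta_k\psi^i,\qquad\Phi'=\Phi\cup\{h^1,\dots,h^k\}.
\]
We restrict $x$ to an invariant set of full measure on which, for all $f\in\cF_k$, $a\in\cS_k$ and $N$, the function $|A_N^af^\sharp-\int f^\sharp|$ is bounded by its $L^\infty$ norm.

For each pair $(x,y)$ with $y\in Y_k$, apply Lemma \ref{patch} with $\kappa_s=\kappa_{T^sx}$ and with the families
\[
f_s=f\quad(f\in\cF_k),\qquad\quad f_s(z)=\varphi(T^sx)\,z_i(0)\quad(\varphi\in\Phi',\ i\leqslant k).
\]
The admissible choices $(\omega_q)$ form a nonempty closed subset of a fixed product of finite sets. This subset is given by countably many conditions, each involving finitely many $\omega_q$ and measurable in $(x,y)$. Taking its lexicographically first element, for a fixed enumeration of the indices $q$, we obtain a patching $y'$ that depends measurably on $(x,y)$.

Let $Y'$ be the orbit closure of all these patchings, and let $\lambda^\circ$ be the law of $(x,y')$ when $(x,y)$ has law $\lambda_k$. The probability measures on $X\times Y'$ with first marginal $\mu$ form a compact set, in the topology given by the test functions $\varphi(x)f(y)$ with $\varphi\in L^\infty(\mu)$ and $f\in C(Y')$. Let $\lambda'$ be a limit point of $\frac1N\sum_{n=1}^N(T\times\sigma)^n_*\lambda^\circ$. It is a joining. Put $Y_{k+1}=Y'\times\{0,1\}^\Z$, and obtain $\lambda_{k+1}$ from $\lambda'$ by adding the row $y_{k+1}(t)=\one_{B_{k+1}}(T^tx)$.

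It is enough to verify (I) and (II) for the patchings themselves. Let $j\leqslant k$. A word of length $R_j$ contains at most one cut. If it contains none, it is a word of $Y_k$. If it contains a cut, then the first $j$ rows of the two parts are words of $Y_j$, because the cut is clean for both points that meet there. This proves (I).

Next, take a position at distance more than $R_k$ from all cuts. If it is clean for the point of $Y_k$ from which $y'$ is copied there, then it is clean in the sense of $Y_{k+1}$. There are $O(|I|/\ell+1)$ cuts within distance $R_k$ of an interval $I$. So $I$ contains at most
\[
\theta_k|I|+O\big((H_k+R_k)(|I|/\ell+1)\big)
\]
positions that are not clean. For $\ell$ large this proves (II), and the construction is complete.

We record two consequences of (ii). For $f\in\cF_k$ and $a\in\cS_k$, (ii) and (d) give
\[
e^a(Y_{k+1},f)\leqslant(1-\eta_k)e^a(Y_k,f)+4\delta_k.
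\]
Since $\sum\eta_k=\infty$ and $\sum\delta_k<\infty$, it follows that
\begin{equation}\label{ezero}
e^a(Y_k,f)\to0\quad\text{for all }a\in\cS\text{ and }f\in\bigcup_j\cF_j.
\end{equation}
Now integrate (ii), for $a_n=n$ and $t=0$, with respect to $\lambda_k$, and let $N\to\infty$. Together with (c) this gives the first of the estimates
\begin{equation}\label{weak}
\abs{\langle g_{k+1}^i-h^i,\varphi\rangle}\leqslant2\delta_k\quad(\varphi\in\Phi'),\qquad\abs{\langle\psi^i-g_k^i,\varphi\rangle}\leqslant\delta_k\quad(\varphi\in\Phi),
\end{equation}
where the inner product is that of $L^2(\mu)$. The second estimate is (b).

\subsection{The limit}
\begin{Lemma}\label{sharp}
For each $i$, the functions $g_k^i$ converge in $L^1$ to the indicator of a set $C_i$. Moreover $\mu(B_i\triangle C_i)\to0$ as $i\to\infty$.
\end{Lemma}
\begin{proof}
We drop the superscript $i$. Let $\mathcal V(g)=\int g(1-g)\,d\mu$, and note that
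\begin{equation}\label{Vid}
\mathcal V(g')=\mathcal V(g)+\langle g'-g,1-2g\rangle-\|g'-g\|_2^2.
\end{equation}
At step $k$ put $\tau=\langle\psi-g_k,1-2g_k\rangle$, so that $|\tau|\leqslant3\delta_k$ by (\ref{weak}). Since $\psi$ takes only the values $0$ and $1$, we have $\mathcal V(\psi)=0$, and (\ref{Vid}) gives $\|\psi-g_k\|_2^2=\mathcal V(g_k)+\tau$. As $h-g_k=\eta_k(\psi-g_k)$, another application of (\ref{Vid}) gives
\[
\mathcal V(h)=(1-\eta_k^2)\mathcal V(g_k)+(\eta_k-\eta_k^2)\tau.
\]
By (\ref{Vid}) and (\ref{weak}) we also have $\mathcal V(g_{k+1})\leqslant\mathcal V(h)+6\delta_k$. Hence
\[
\mathcal V(g_{k+1})\leqslant(1-\eta_k^2)\mathcal V(g_k)+7\delta_k.
\]
Since $\sum\eta_k^2=\infty$, we conclude that $\mathcal V(g_k)\to0$.

By (\ref{weak}), $\abs{\langle g_{j+1}-g_j,1-2g_k\rangle}\leqslant9\delta_j$ for $j\geqslant k\geqslant i$. So for $l>k$
\begin{align*}
\|g_l-g_k\|_1&\leqslant\int\big(g_l(1-g_k)+g_k(1-g_l)\big)\,d\mu\\
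&=2\mathcal V(g_k)+\langle g_l-g_k,1-2g_k\rangle\leqslant2\mathcal V(g_k)+9\sum_{j\geqslant k}\delta_j.
\end{align*}
Thus $(g_k)$ converges in $L^1$. The functional $\mathcal V$ vanishes at the limit, which is therefore an indicator $\one_{C_i}$. Taking $k=i$, where $g_i=\one_{B_i}$, we get $\mu(B_i\triangle C_i)\leqslant9\sum_{j\geqslant i}\delta_j$.
\end{proof}

The measure algebra has no isolated points, so the sets $C_i$ are dense in it. Therefore the equivariant map
\[
\Psi:X\to(\{0,1\}^\N)^\Z,\qquad\Psi(x)=\big(\one_{C_i}(T^tx)\big)_{i,t},
\]
is an isomorphism between $\mu$ and $\nu=\Psi_*\mu$. Let $Y=\supp\nu$. We have
\[
\lambda_k\{y_i(t)\neq\one_{C_i}(T^tx)\}=\|g_k^i-\one_{C_i}\|_1\to0.
\]
So any word that occurs in the first $j$ rows of $Y$ also occurs in the first $j$ rows of $Y_k$ for all large $k$. By (I), every such word of length $R_j$ is a concatenation of at most two words of $Y_j$.

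Fix $a\in\cS$, with constants $C,c$, and $f\in\bigcup_j\cF_j$. For large $N$ let $k$ be defined by $R_k/2<|a_N|\leqslant R_{k+1}/2$. Then $f\in\cF_k$, $a\in\cS_k$, and $|a_N|+2k\leqslant R_{k+1}$. Lemma \ref{cuts} with $s=1$, Lemma \ref{transient} and (\ref{Rk}) give
\[
D_N^a(Y,f)\leqslant3D_N^a(Y_{k+1},f)+\frac{4k}N\leqslant78\,e^a(Y_k,f)+O\left(\frac1k+C\eta_k^c\right).
\]
By (\ref{ezero}) this tends to $0$ as $N\to\infty$. The functions $f$ span a dense subspace of $C(Y)$, so $\sup_{y,z\in Y}|A_N^af(y)-A_N^af(z)|\to0$ for every $f\in C(Y)$.

Integrating over $z$ with respect to any invariant measure $\nu'$ on $Y$, we see that $A_N^af\to\int f\,d\nu'$ uniformly. Hence $\nu$ is the only invariant measure, and $Y$ is $\cS$-uniform. As $\nu$ has full support, $Y$ is minimal. This proves (3)$\Rightarrow$(1).

\section{The Pinsker factor}\label{secpinsker}

If $X$ satisfies (1), then each of its factors satisfies (2), and hence also (1). So (1) implies (4), and it remains to deduce (3) from (4).

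Let $\Pi$ be the Pinsker $\sigma$-algebra of $X$. Fix a partition $\cP=(B_1,\dots,B_d)$, a finite $\cS_0\subset\cS$, and $\eps\in(0,1)$. We write $|\cdot|$ for the $\ell^1$ norm on $\R^d$, and $\Delta\subset\R^d$ for the simplex of probability vectors. Let
\[
u=(\one_{B_1},\dots,\one_{B_d}),\qquad p=\E[u\,|\,\Pi].
\]
The standard facts about entropy used below can be found in \cite{Gl}.

\begin{Lemma}\label{cutoff}
Let $G\in\Pi$ and $f=(u-p)\one_G$. There are $N_0$ and a measurable $\chi:X\to[0,1]$ with $\int\chi\,d\mu\geqslant1-\eps$ such that $\|A_N^a(\chi f_i)\|_\infty\leqslant\eps$ for all $i\leqslant d$, $a\in\cS_0$ and $N\geqslant N_0$.
\end{Lemma}
\begin{proof}
Suppose that for a given $N_0$ there is no such $\chi$. We will reach a contradiction if $N_0$ is large.

The functions $\chi:X\to[0,1]$ with $\int\chi\geqslant1-\eps$ form a convex, weak-$*$ compact set $\mathcal K$. Consider the convex set of finitely supported families $(h_{i,a,N})$ of $L^1$ functions, with $i\leqslant d$, $a\in\cS_0$, $N\geqslant N_0$, and $\sum\|h_{i,a,N}\|_1\leqslant1$. For every $\chi\in\mathcal K$ the supremum of $\sum\langle A_N^a(\chi f_i),h_{i,a,N}\rangle$ over these families exceeds $\eps$. It is lower semicontinuous in $\chi$, so its minimum over $\mathcal K$ exceeds $\eps$ too. By the minimax theorem \cite{Si}, there is a single family such that
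\[
\int\chi\,f\cdot F\,d\mu>\eps\quad\text{for all }\chi\in\mathcal K,\qquad\text{where }F_i=\sum_{a,N}(A_N^a)^*h_{i,a,N}.
\]
Since $\int|F|\leqslant1$, the function $\chi=\min(1,1/(\eps|F|))$ belongs to $\mathcal K$. For this choice $\chi F=\tau(F)$, where $\tau$ is the radial retraction of $\R^d$ onto the ball of radius $1/\eps$. The map $\tau$ is $2$-Lipschitz.

We now replace $F$ by a function of small entropy. Let $\theta=(\eps/4d)^2$. Let $\widetilde T$ be the product of $T$ and a Bernoulli shift, which provides independent uniform variables indexed by $(i,a,N)$ and by time. Using the variables at time $0$, round each $h_{i,a,N}/(\theta N)$ at random to one of the two nearest integers, without changing its mean. Call the result $\xi_{i,a,N}$. Conditionally on $x$, the expectation of $|\xi_{i,a,N}|$ and the variance of $\xi_{i,a,N}$ are both at most $|h_{i,a,N}(x)|/(\theta N)$. Put
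\[
\widetilde F_i=\theta\sum_{a,N}\sum_{n=1}^N\xi_{i,a,N}\circ\widetilde T^{-a_n}.
\]
Conditionally on $x$ the summands are independent, because the $a_n$ are distinct. So $\widetilde F_i$ has conditional mean $F_i$ and conditional variance at most $\theta\sum_{a,N}(A_N^a)^*|h_{i,a,N}|$. Thus $\|\widetilde F_i-F_i\|_2\leqslant\sqrt\theta$, and
\begin{equation}\label{corr}
\int f\cdot\tau(\widetilde F)>\eps-2d\sqrt\theta=\eps/2.
\end{equation}

By Gibbs' inequality, an integer-valued random variable $\zeta$ has entropy
\[
H(\zeta)\leqslant s\,\E|\zeta|+\log\sum_{j\in\Z}e^{-s|j|}\leqslant s\,\E|\zeta|+4e^{-s}\qquad(s\geqslant1).
\]
We apply this to $\xi_{i,a,N}$ with $s=\sqrt N$. For the whole vector $\xi=(\xi_{i,a,N})$ we get
\[
H(\xi)\leqslant\omega(N_0):=\frac1{\theta\sqrt{N_0}}+4d|\cS_0|\sum_{N\geqslant N_0}e^{-\sqrt N},
\]
which tends to $0$ as $N_0\to\infty$.

Let $\cZ$ be the $\widetilde T$-invariant $\sigma$-algebra generated by $\xi$ and $\Pi$. The entropy of $\widetilde T$ on $\cZ$ is at most $\omega(N_0)$. So for every $n\geqslant1$
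\[
H\Big(\cP\,\Big|\bigvee_{j\geqslant n}T^{-j}\cP\Big)\leqslant h(T^n,\cP)\leqslant n\,\omega(N_0)+H(\cP\,|\,\cZ).
\]
The tail $\sigma$-algebra of $\cP$ is contained in $\Pi$, so the limit of the left side as $n\to\infty$ is at least $H(\cP\,|\,\Pi)$. Choosing first $n$ and then $N_0$ large, we can make $H(\cP\,|\,\Pi)-H(\cP\,|\,\cZ)$ as small as we like. The function $\one_G\tau(\widetilde F)$ is $\cZ$-measurable and bounded by $1/\eps$. By Pinsker's inequality,
\[
\int f\cdot\tau(\widetilde F)\leqslant\frac1\eps\int\big|\E[u\,|\,\cZ]-p\big|\leqslant\frac1\eps\sqrt{2\big(H(\cP\,|\,\Pi)-H(\cP\,|\,\cZ)\big)}.
\]
For large $N_0$ this contradicts (\ref{corr}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}, \textup{(4)}$\Rightarrow$\textup{(3)}]
The Pinsker factor satisfies (3). Approximate $p$ uniformly by a $\Pi$-measurable function with finitely many values $v\in\Delta$. Apply (3) to its level sets, with a sufficiently small tolerance, and form the sum $g^0=\sum_vg_v\,v$. This gives a $\Pi$-measurable $g^0:X\to\Delta$ with
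\[
\int|g^0-p|\,d\mu\leqslant\eps^2,\qquad\limsup_{N\to\infty}\Big\|A_N^ag_i^0-\int g_i^0\,d\mu\Big\|_\infty\leqslant\eps
\]
for all $i$ and $a\in\cS_0$. The set $G=\{|g^0-p|\leqslant\eps\}$ belongs to $\Pi$, and $\mu(G)\geqslant1-\eps$. Take $f$ and $\chi$ from Lemma \ref{cutoff}, and define $g:X\to\Delta$ by
\[
g=\chi u+(1-\chi)p\ \text{ on }G,\qquad g=g^0\ \text{ outside }G.
\]
Then $\int|g-u|\,d\mu\leqslant4\eps$, and $|g-(g^0+\chi f)|\leqslant\eps$ everywhere. So $\limsup_N\|A_N^ag_i-\int g_i^0\|_\infty\leqslant3\eps$, and hence $\limsup_N\|A_N^ag_i-\int g_i\|_\infty\leqslant6\eps$. As $\eps$ was arbitrary, (3) holds.
\end{proof}

A K-system has a trivial Pinsker factor, so Corollary \ref{Kcor} follows.

\section{Divergence in models of an arbitrary system}\label{secbad}

\begin{proof}[Proof of Theorem \ref{bad}]
By the Jewett--Krieger theorem, the system has a strictly ergodic model $(Y_0,S,\nu)$ on the Cantor set. It has no periodic points. We will add one binary coordinate to it.

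List all triples consisting of a sequence from $\cS$, a clopen subset of $Y_0\times\{0,1\}^\Z$ and a symbol from $\{0,1\}$ as $(a^{(k)},U_k,\eps_k)$, $k\geqslant1$, with each triple repeated infinitely often. We will choose integers $1\leqslant M_1<M_2<\dots$ and clopen sets $D_k\subset Y_0$ with
\begin{equation}\label{sep}
D_k\cap S^tD_k=\emptyset\quad\text{for }0<|t|\leqslant M_k.
\end{equation}
Put $M_k'=M_1+\dots+M_k$ and $\beta_k=12M_k'/M_{k+1}$. We always require $\beta_k\leqslant2^{-k}$.

Given $D_1,\dots,D_k$ and $y\in Y_0$, we define the \emph{$k$-survivors} of levels $j=k,k-1,\dots,1$ in turn. An integer $t$ is a $k$-survivor of level $j$ if $S^ty\in D_j$ and no $k$-survivor of a higher level lies within distance $M_j$ of $t$. Let $\xi_k(y)=1$ if $0$ is a $k$-survivor of a level $j$ with $\eps_j=1$, and $\xi_k(y)=0$ otherwise. Put $\xi_0=0$. The maps
\[
\Theta_k:Y_0\to Y_0\times\{0,1\}^\Z,\qquad\Theta_k(y)=\big(y,(\xi_k(S^ty))_{t\in\Z}\big),
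\]
are continuous and equivariant.

Let $k<l$. The $l$-survivors of levels greater than $k$ are more than $M_{k+1}$ apart, by their definition and (\ref{sep}). By downward induction on $j\leqslant k$, the sets of $k$-survivors and $l$-survivors of level $j$ can differ only within distance $M_j+\dots+M_k$ of these points. Therefore
\begin{equation}\label{near}
\begin{gathered}
\xi_k(S^ty)=\xi_l(S^ty)\text{ unless $t$ is within distance $M_k'$}\\
\text{of an $l$-survivor of level greater than $k$.}
\end{gathered}
\end{equation}
In particular, for $k\geqslant1$ and every interval $I$ with $|I|\geqslant M_{k+1}$,
\begin{equation}\label{density}
\#\{t\in I:\xi_k(S^ty)\neq\xi_l(S^ty)\}\leqslant\beta_k|I|.
\end{equation}
Integrating, we get $\nu(\xi_k\ne\xi_l)\leqslant\beta_k$. So $\xi_k$ converges almost everywhere to a function $\xi$, and $\nu(\xi_k\ne\xi)\leqslant\beta_k$. For almost every $y$, (\ref{density}) also holds with $\xi$ in place of $\xi_l$.

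Define $\Theta$ from $\xi$ in the same way as $\Theta_k$ from $\xi_k$, and let $Y=\supp\Theta_*\nu$. Since $\Theta$ is injective, $Y$ is a model of our system. Let $F:Y_0\times\{0,1\}^\Z\to[0,1]$ be continuous and depend on the second factor only through the coordinates in $[-B,B]$. By (\ref{density}), the Birkhoff averages of $F\circ\Theta$ and $F\circ\Theta_k$ of length at least $M_{k+1}$ differ almost everywhere by at most $(2B+1)\beta_k$. The averages of $F\circ\Theta_k$ converge uniformly to a constant, since $Y_0$ is uniquely ergodic. As $\beta_k\to0$, the averages of $F$ converge to a constant uniformly on a dense subset of $Y$, and so on all of $Y$. Thus $Y$ is uniquely ergodic. The invariant measure has full support, so $Y$ is minimal.

It remains to choose $D_k$ and $M_{k+1}$, given $D_1,\dots,D_{k-1}$ and $M_1,\dots,M_k$. If $\Theta_{k-1}^{-1}U_k$ is empty, put $D_k=\emptyset$. Otherwise write $a=a^{(k)}$, and let $B$ be such that $U_k$ depends on the second factor only through the coordinates in $[-B,B]$. As $a$ is sparse, there is $N\geqslant k$ for which the set
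\[
G=\{n\leqslant N:\ n\text{ is $M_k$-isolated and }|a_n|>B+M_k'\}
\]
has more than $(1-1/k)N$ elements. Choose a nonempty clopen $V\subset\Theta_{k-1}^{-1}U_k$ with $V\cap S^tV=\emptyset$ for $0<|t|\leqslant2|a_N|$, and put
\[
D_k=\bigcup_{n\in G}S^{a_n}V.
\]
Then (\ref{sep}) holds. For $y\in V$ we have $\xi_k(S^{a_n}y)=\eps_k$ for all $n\in G$. Moreover $S^ty\notin D_k$ for $|t|\leqslant B+M_k'$, so (\ref{near}) shows that $\Theta_k(y)\in U_k$.

Take $M_{k+1}$ so large that $(2|a_N|+1)\beta_k<\nu(V)$. Then for a set of $y\in V$ of positive measure, $\xi(S^ty)=\xi_k(S^ty)$ for all $|t|\leqslant|a_N|$. Hence $U_k$ contains a point $(y,w)\in Y$ with $w(a_n)=\eps_k$ for more than $(1-1/k)N$ indices $n\leqslant N$.

If a clopen set $U$ meets $Y$, then it has positive measure, and so $\Theta_{k-1}^{-1}U\neq\emptyset$ for all large $k$. Consequently, for all $a\in\cS$, $\eps\in\{0,1\}$ and $m\in\N$, the open set
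\[
\bigcup_{N\geqslant m}\big\{(y,w)\in Y:\#\{n\leqslant N:w(a_n)=\eps\}>(1-1/m)N\big\}
\]
is dense in $Y$. The theorem follows with $E=\{(y,w)\in Y:w(0)=1\}$.
\end{proof}

\end{document}
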